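\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title{The logarithmic law for determinants of random Toeplitz and Hankel matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a central limit theorem for the logarithm of the absolute determinant of an $n\times n$ symmetric Toeplitz matrix, and of a Hankel matrix, built from i.i.d.\ entries. The entries have finite moments and a bounded density which is bounded below on some interval. The fluctuations have order $\sqrt n$. The centering does not depend on the law of the entries, and the limiting variance is a strictly increasing affine function of their fourth moment. The main step writes the log-determinant as a sum over dyadic frequency intervals of small terms, each depending only on the values of the symbol in one interval.
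\end{abstract}

\section{Introduction}

The determinant of a random matrix is well understood when it factorizes into independent, or nearly independent, variables. For a matrix with independent Gaussian entries, its squared modulus is a product of independent $\chi^2$ variables, so that its logarithm is asymptotically normal \cite{Go}. A statement of this kind is called a \emph{logarithmic law}. Following work of Girko, Nguyen and Vu \cite{NV} proved it for independent entries with subexponential tails. For Wigner matrices it is due to Tao and Vu \cite{TV} under a moment matching condition, which was relaxed in \cite{BM}. In all these cases the variance has order $\log n$. Hankel determinants of uniformly distributed moment sequences also factorize, through the canonical moments, and their fluctuations were found in \cite{DT}.

No such factorization is available for Toeplitz and Hankel matrices with independent entries. The study of their spectra was proposed by Bai \cite{Bai}. The limiting spectral distributions were obtained by Bryc, Dembo and Jiang \cite{BDJ}, and in the Toeplitz case also by Hammond and Miller \cite{HM}. Sen and Vir\'ag \cite{SV1} showed that the Toeplitz limit has a bounded density. Central limit theorems for traces of powers were proved by Chatterjee \cite{Ch} for Gaussian Toeplitz matrices, and by Liu, Sun and Wang \cite{LSW} for general entries and related patterns. Norms of inverses of Gaussian Toeplitz matrices were studied in \cite{PSZ}. These results do not reach the logarithm, which is singular in the middle of the spectrum. To our knowledge, the logarithmic law has remained open for both ensembles, even for Gaussian entries.

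In this paper we prove it, for entries with a density (Theorem \ref{main}). Both the centering and the scale are explicit: the log-determinant equals $\frac n2\log n+n\int\log|x|\,d\mu(x)$, where $\mu$ is the limiting spectral distribution, plus an asymptotically Gaussian term of order $\sqrt n$.

There are two obstacles. First, the matrix contains only $O(n)$ independent variables, so that it cannot be exposed row by row. Second, smoothing the logarithm at a scale $\eta$ may change the log-determinant of the normalized matrix by an amount of order $n\eta$. This asks for $\eta\ll n^{-1/2}$, whereas replacing one entry is already a perturbation of norm about $n^{-1/2}$. Resolvent expansions therefore stop short of the required scale.

We work instead with the values of the symbol on a grid, as in \cite{SV1,SV2}. In these coordinates, disjoint frequency intervals are coupled by matrices of small numerical rank, a fact which underlies fast Toeplitz solvers \cite{MRT,CGSXZ}. We deduce that the log-determinant is additive over frequency intervals, up to polylogarithmic errors. Only intervals of length at most $n^{11/20}$ then matter, and on most pairs of such intervals the symbol is close in total variation to a Gaussian vector. The necessary bounds on inverses come from a symmetry: the squared entries of the relevant inverse are, up to sign, second derivatives of the log-determinant.

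Section \ref{sec:rep} contains the deterministic representation, and Section \ref{sec:law} states the logarithmic law. In Section \ref{sec:random} we describe the distribution of the Fourier coordinates, and in Section \ref{sec:poly} the fluctuations of their polynomial statistics. The main theorem is proved in Section \ref{sec:proof} from the lemmas of these sections, whose proofs are collected in Section \ref{sec:tech}.

\section{Toeplitz determinants and their representation}
\label{sec:rep}

We treat the two ensembles together and distinguish them by a parameter $\beta\in\{1,2\}$. Given real numbers $(a_k)_{-n<k\le n}$, let
\[T_n=(a_{r-s})_{0\le r,s<n}.\]
For $\beta=1$ we impose $a_{-k}=a_k$, so that $T_n$ is a symmetric Toeplitz matrix. For $\beta=2$ there is no constraint. Reversing the order of the columns then turns $T_n$ into a general Hankel matrix, with the same singular values. The number $a_n$ does not appear in $T_n$ and is included for convenience.

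\subsection{Encoding via the symbol}

For $-n\le j<n$ and $0\le r<n$, put $\theta_j=\pi j/n$ and
\[d_j=\frac1{\sqrt{2n}}\sum_{-n<k\le n}a_ke^{\ii k\theta_j},\qquad
\Phi_{jr}=\frac1{\sqrt{2n}}e^{\ii(r-\frac{n-1}2)\theta_j}.\]
Then $d_{-j}=\bar d_j$ for $|j|<n$. The numbers $d_0$ and $d_{-n}$ are real, and all the $d_j$ are real if $\beta=1$. With $D=\operatorname{diag}(d_j)$, orthogonality of characters gives $\Phi^*\Phi=I$ and $\Phi^*D\Phi=T_n/\sqrt{2n}$. The projection $P=\Phi\Phi^*$ is real, with entries
\[P_{jl}=\frac{\sin(\pi(j-l)/2)}{2n\sin(\pi(j-l)/2n)},\qquad P_{jj}=\frac12 .\]

For any complex diagonal matrix $D$ and any real symmetric matrix $0\le Q\le I$ of the same size $\nu$, define
\[M(D,Q)=DQ-\ii(I-Q),\qquad K(D,Q)=2+\nu+\|D\|+\|M(D,Q)^{-1}\| .\]
The singular values of $M(D,Q)$ lie in $[1/K,K]$, where $K=K(D,Q)$. With respect to $\operatorname{ran}P\oplus\ker P$, the matrix $M(D,P)$ is block lower triangular, with diagonal blocks $PDP$ and $-\ii I$. Hence
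\begin{equation}\label{detM}
|\det M(D,P)|=(2n)^{-n/2}|\det T_n| .
\end{equation}

Let $\mathcal L$ be the set of functions $\varphi$ on $(0,\infty)$ with $\varphi(1)=0$ and $|\varphi(s)-\varphi(t)|\le|\log s-\log t|$. We write $\varphi[M]$ for the sum of $\varphi$ over the singular values of $M$, so that $\log[M]=\log|\det M|$. The adjoints of $M(D,P)$ and $PDP$ agree on $\operatorname{ran}P$. By the min-max principle,
\begin{equation}\label{minmax}
\varphi[T_n/\sqrt{2n}]\le\varphi[M(D,P)]\qquad\text{if $\varphi$ is nonnegative and nonincreasing.}
\end{equation}

\subsection{Local determinants}

Let $S_m$ be the $m\times m$ discrete sine kernel matrix,
\[(S_m)_{jl}=\frac{\sin(\pi(j-l)/2)}{\pi(j-l)},\qquad (S_m)_{jj}=\frac12 .\]
It is the Toeplitz matrix of the indicator of a half circle, so that $0\le S_m\le I$. The next lemma bounds the cost of cutting the set of frequencies into intervals.

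\begin{lem}\label{glue}
Let $(Q,Q')$ be one of the pairs
\[(S_{m+m'},\ S_m\oplus S_{m'}),\qquad (P,\ S_1\oplus S_{n-1}\oplus S_1\oplus S_{n-1}).\]
If $D$ is diagonal and $K=\max\{K(D,Q),K(D,Q')\}$ is finite, then for all $\varphi\in\mathcal L$,
\[\big|\varphi[M(D,Q)]-\varphi[M(D,Q')]\big|\le C\log^3K,\]
where $C$ is an absolute constant.
\end{lem}

We identify $\R^\beta$ with $\R$ or $\mathbb C$. For $x\in(\R^\beta)^m$, set $D_x=\beta^{-1/2}\operatorname{diag}(x_1,\dots,x_m)$ and
\begin{equation}\label{deff}
f^\varphi_m(x)=\varphi[M(D_x,S_m)]+\varphi[M(-D_x,S_m)],\qquad f_m=f_m^{\log}.
\end{equation}
These functions are even and do not depend on $n$. The \emph{Fourier coordinates} of $T_n$ are
\[y_j=\sqrt\beta\,d_j\in\R^\beta,\qquad 1\le j\le n-1,\]
and we write $y_B=(y_j)_{j\in B}$ for a set $B$ of frequencies.

In the second case of Lemma \ref{glue}, the block of $M(D,Q')$ with positive frequencies is $M(D_y,S_{n-1})$. The block with frequencies $-n<j<0$, read in reverse order, is $M(\bar D_y,S_{n-1})=-\overline{M(-D_y,S_{n-1})}$. The two remaining blocks are scalars of modulus at least $1/2$. Therefore
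\begin{equation}\label{top}
\big|\varphi[M(D,P)]-f^\varphi_{n-1}(y)\big|\le C\log^3K,
\end{equation}
where now $K$ is the largest of the three numbers $K(D,P)$, $K(\pm D_y,S_{n-1})$.

\section{The logarithmic law}
\label{sec:law}

From now on, the variables $a_0,\dots,a_n$ (if $\beta=1$) or $a_{-n+1},\dots,a_n$ (if $\beta=2$) are independent copies of a real random variable $\xi$ satisfying the following assumption.
\begin{itemize}
\item[(A)] $\E\xi=0$, $\E\xi^2=1$ and all moments of $\xi$ are finite. Moreover $\xi$ has a bounded density, which is bounded below by a positive constant on some interval.
\end{itemize}
For instance, $\xi$ may be a standardized Gaussian, uniform or exponential variable.

By Theorems 1.1 and 1.2 of \cite{BDJ}, the empirical eigenvalue distribution of a symmetric Toeplitz matrix with i.i.d.\ entries of variance one, divided by $\sqrt n$, converges weakly, almost surely, to a probability measure $\mu_1$. The same holds for Hankel matrices, with a limit $\mu_2$. Neither limit depends on the law of the entries.

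\begin{thm}\label{main}
Let $\beta\in\{1,2\}$. The function $\log|x|$ is integrable with respect to $\mu_\beta$. There are finite constants $s_\beta\ge0$ and $t_\beta\ge1/(4\beta)$, depending only on $\beta$, such that under {\rm(A)}
\[\frac1{\sqrt n}\Big(\log|\det T_n|-\frac n2\log n-n\int\log|x|\,d\mu_\beta(x)\Big)\]
converges in distribution to the centered normal law with variance
\[s_\beta+t_\beta\,(\E\xi^4-1)>0 .\]
\end{thm}

\begin{rem}
For $\beta=2$ the theorem covers both Hankel matrices and nonsymmetric Toeplitz matrices. For $\beta=1$, the integrability of the logarithm also follows from \cite{SV1}. The constants $s_\beta$ and $t_\beta$ are obtained as limits of Gaussian integrals, and we have no closed form for them. The density is used in Lemmas \ref{inverse} and \ref{compare}, so that discrete entries are not covered.
\end{rem}

In particular, the first order behavior of the determinant is universal.

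\begin{cor}
Under {\rm(A)}, $n^{-1/2}|\det T_n|^{1/n}$ converges in probability to $\exp\int\log|x|\,d\mu_\beta(x)>0$.
\end{cor}

\section{Distribution of the Fourier coordinates}
\label{sec:random}

In what follows, constants may depend on the law of $\xi$, and $n$ is large. The letter $\gamma$ denotes the standard Gaussian measure in any dimension, $\gamma(G)$ is the mean of a function $G$, and $|\cdot|$ is the Euclidean norm of a vector or a tensor.

\subsection{Cumulants}

For $\beta=1$, let $N=n+1$ and $b=(a_0/\sqrt2,a_1,\dots,a_{n-1},a_n/\sqrt2)$. Then
\[y_j=\frac{b_0+(-1)^jb_n}{\sqrt n}+\sqrt{\frac2n}\sum_{k=1}^{n-1}b_k\cos k\theta_j .\]
For $\beta=2$, let $N=2n$ and $b=(a_k)_{-n<k\le n}$. Then $y_j=n^{-1/2}\sum_kb_k(\cos k\theta_j,\sin k\theta_j)$. In both cases $y=Ub$, where $U$ has orthonormal rows and entries bounded by $\sqrt{2/n}$. We write $U_B$ for the rows belonging to a set $B$ of frequencies. For $\beta=1$, the indices $k=0,n$ are called exceptional.

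Besides (A), we also allow the \emph{reference case}, in which $b$ is a standard Gaussian vector. Then $y$ has exactly the law $\gamma$. This case differs from Gaussian entries only in the variances of the exceptional coordinates, and all the statements and proofs below apply to it.

We call frequencies $j_1,\dots,j_s$, not necessarily distinct, \emph{resonant} if $\pm j_1\pm\dots\pm j_s\equiv0\pmod{2n}$ for some choice of signs. Let $\kappa_s$ denote the cumulant of order $s$. The joint cumulant of $s$ scalar coordinates of $y$ is $\sum_k\kappa_s(b_k)U_{i_1k}\cdots U_{i_sk}$. Up to the terms with exceptional indices, this is a multiple of a sum of products of sines and cosines over all $k$ modulo $2n$. So for $s\ge2$ it differs from the corresponding cumulant of $\gamma$ by at most
\begin{equation}\label{cum}
C_s\,n^{-s/2}\big(1+n\,\mathbf 1\{s\ge3\text{ and the frequencies are resonant}\}\big).
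\end{equation}
In particular, all moments of the $y_j$ are bounded uniformly in $j$ and $n$.

\subsection{Invertibility}

\begin{lem}\label{inverse}
\begin{itemize}
\item[(i)] For every $r\ge1$, the functions $x\mapsto\log K(\pm D_x,S_m)$ have norm at most $C_r\log(2m)$ in $L^r(\gamma)$.
\item[(ii)] There is a constant $C$ such that the following event $\Omega_n$ has probability tending to one: $K(D,P)\le n^C$, and $K(\pm D_{y_B},S_{|B|})\le n^C$ for all intervals $B\subset\{1,\dots,n-1\}$.
\end{itemize}
\end{lem}

\subsection{Comparison with Gaussian coordinates}

The coordinates $y_j$ are dependent in general. The next lemma quantifies this dependence for sets of frequencies which may be much larger than $\sqrt n$.

\begin{lem}\label{compare}
Let $m\le n^{11/20}$, and let $B\subset\{1,\dots,n-1\}$ have at most $2m$ elements and contain no resonant triple. For every bounded measurable function $G$,
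\[|\E G(y_B)-\gamma(G)|\le C\,\frac{m^{7/4}}n\Big(\|G\|_{L^2(\gamma)}+n^{-1/60}\|G\|_\infty\Big).\]
\end{lem}

Let $\mathcal D(m)$ be the partition of $\{1,\dots,n-1\}$ into consecutive intervals of length $m$, the last one being possibly shorter. We use Lemma \ref{compare} only through the following consequence. Since the centering is Gaussian, it controls the bias as well as the variance.

\begin{lem}\label{variance}
Let $m\le n^{11/20}$ and $A>0$. Suppose that the functions $G_B$, $B\in\mathcal D(m)$, satisfy $\gamma(G_B)=0$, $\|G_B\|_{L^2(\gamma)}\le A$ and $\|G_B\|_\infty\le n^{1/120}A$. Then
\[\E\Big(\sum_{B\in\mathcal D(m)}G_B(y_B)\Big)^2\le CA^2\,n\,m^{-1/4}.\]
\end{lem}

\section{Polynomial statistics}
\label{sec:poly}

Fix $m\ge1$ and an even real polynomial $p$ on $\R^{\beta m}$ with $\gamma(p)=0$. Put
\[Z_n(p)=\frac1{\sqrt n}\sum_{B\in\mathcal D(m),\,|B|=m}p(y_B),\qquad
v(p)=\frac{\gamma(p^2)}m,\qquad \Theta(p)=\frac12\gamma(\nabla^2p).\]
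The following lemma is close to the limit theorems of Fay and Soulier \cite{FS} for functionals of the periodogram, where the fourth cumulant appears in the same way.

\begin{lem}\label{polyclt}
There is a number $w(p)$, independent of the law of $\xi$, with
\[\frac1\beta\Big(\frac{\tr\Theta(p)}m\Big)^2\le w(p)\le\frac{v(p)}2,\]
such that $Z_n(p)$ converges in distribution to $\mathcal N\big(0,\,v(p)+\kappa_4(\xi)w(p)\big)$.
\end{lem}

\section{Proof of Theorem \ref{main}}
\label{sec:proof}

We first find the centering, then approximate the fluctuations by polynomial statistics, and finally identify the variance.

\subsection{The centering}

For $\varphi\in\mathcal L$, let $g_m^\varphi=\gamma(f_m^\varphi)$. Lemma \ref{glue} and Lemma \ref{inverse}(i) give, uniformly in $\varphi$,
\begin{equation}\label{additive}
|g^\varphi_{m+m'}-g^\varphi_m-g^\varphi_{m'}|\le C\log^3(m+m').
\end{equation}
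Taking $m=m'=2^h$, we see that $2^{-h}g^\varphi_{2^h}$ converges to a number $\chi(\varphi)$, and that $|g^\varphi_{2^h}-2^h\chi(\varphi)|\le C(h+1)^3$. Writing $m$ in base two and using \eqref{additive} again,
\begin{equation}\label{mean}
|g^\varphi_m-m\chi(\varphi)|\le C\log^4(2m),\qquad m\ge1 .
\end{equation}
We drop $\varphi$ from the notation when $\varphi=\log$, and define
\[X_n=\frac1{\sqrt n}\Big(\log|\det T_n|-\frac n2\log(2n)-n\chi\Big).\]
By \eqref{detM}, \eqref{top}, \eqref{mean} and Lemma \ref{inverse}(ii),
\begin{equation}\label{reduction}
X_n=n^{-1/2}\big(f_{n-1}(y)-g_{n-1}\big)+o_{\PP}(1).
\end{equation}

\subsection{Approximation by polynomial statistics}

We claim that for every $\varepsilon>0$ there are $m$ and $p$ as in Section \ref{sec:poly}, independent of the law of $\xi$, such that
\begin{equation}\label{approx}
X_n=Z_n(p)+W_n+o_{\PP}(1),\qquad\limsup_{n\to\infty}\|W_n\|_{L^2}\le C\varepsilon .
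\end{equation}

For an interval $B$, let $F_B=f_{|B|}(y_B)-g_{|B|}$. Each $B\in\mathcal D(2^h)$ is the union of one or two intervals of $\mathcal D(2^{h-1})$. Set $Y_B=0$ in the first case, and $Y_B=F_B-F_{B'}-F_{B''}$ if $B=B'\cup B''$. For $m=2^{h_0}$, telescoping gives
\begin{equation}\label{telescope}
f_{n-1}(y)-g_{n-1}=\sum_{B\in\mathcal D(m)}F_B+\sum_{h=h_0+1}^{\lceil\log_2n\rceil}\ \sum_{B\in\mathcal D(2^h)}Y_B .
\end{equation}
We view $Y_B$ as a function of $y_B$. It has Gaussian mean zero, and Lemmas \ref{glue} and \ref{inverse} give
\begin{equation}\label{Ybounds}
\|Y_B\|_{L^r(\gamma)}\le C_rh^3,\qquad |Y_B|\le C\log^3n\quad\text{on }\Omega_n .
\end{equation}
On $\Omega_n$, the levels with $2^h>n^{11/20}$ thus contribute $O(n^{9/20}\log^3n)=o(\sqrt n)$ to \eqref{telescope}.

For the other levels we truncate. Given a function $G$, let $G^\flat$ be the function $G\mathbf 1\{|G|\le n^{1/200}\}$ minus its Gaussian mean. For $G=Y_B$, this mean is $O(n^{-2})$, by the first bound in \eqref{Ybounds} with $r$ large. By the second bound, $Y_B=Y_B^\flat+O(n^{-2})$ on $\Omega_n$. There are $O(n)$ intervals in all, so we may replace $Y_B$ by $Y^\flat_B$. Lemma \ref{variance}, with $A=Ch^3$, now yields
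\[\Big\|\sum_{h>h_0,\ 2^h\le n^{11/20}}\ \sum_{B\in\mathcal D(2^h)}Y^\flat_B\Big\|_{L^2}\le C\sqrt n\sum_{h>h_0}h^32^{-h/8}.\]
We fix $h_0$ so that the last sum is at most $\varepsilon$.

It remains to treat the first sum in \eqref{telescope}. On $\Omega_n$ each of its terms is $O(\log n)$, so an incomplete interval may be discarded. The function $f_m-g_m$ is even and has Gaussian moments of all orders. Truncating its Hermite expansion gives an even polynomial $p$ with $\gamma(p)=0$, such that $G=f_m-g_m-p$ satisfies $\|G\|_{L^2(\gamma)}\le\varepsilon$. Since the $y_j$ have bounded moments, $\max_B|G(y_B)|\le n^{1/200}$ with probability tending to one. As before we may replace $G$ by $G^\flat$. For large $n$, Lemma \ref{variance} applies with $A=\varepsilon$, and it bounds the $L^2$ norm of $\sum_BG^\flat(y_B)$ by $C\varepsilon\sqrt n$. Together with \eqref{reduction}, this proves \eqref{approx}.

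\subsection{The limit and its variance}

Let $(m_i,p_i)$ correspond to $\varepsilon=1/i$. By \eqref{approx} and Lemma \ref{polyclt}, the Prokhorov distance between the law of $X_n$ and
\[\mathcal N\big(0,v(p_i)+\kappa_4(\xi)w(p_i)\big)\]
tends to zero when first $n\to\infty$ and then $i\to\infty$. These normal laws therefore form a Cauchy sequence. So their variances converge, and $X_n$ converges in distribution to the limiting normal law.

The reference case shows that $v(p_i)$ has a limit $v$. The uniform law, for which $\kappa_4\ne0$, then shows that $w(p_i)$ has a limit $w$. Hence the limiting variance is always
\[v+\kappa_4(\xi)w=(v-2w)+w(\E\xi^4-1).\]
We set $s_\beta=v-2w$, which is nonnegative by Lemma \ref{polyclt}, and $t_\beta=w$.

To bound $w$ from below, consider the reference case and let $\rho_n=n^{-1/2}(|b|^2-N)$. The difference between $|b|^2$ and the sum of $|y_B|^2$ over the complete intervals of $\mathcal D(m_i)$ is a $\chi^2$ variable with $O(m_i)$ degrees of freedom. By the classical central limit theorem, $(Z_n(p_i),\rho_n)$ has a Gaussian limit. Its second component has variance $2\beta$, and its covariance is $\gamma(p_i|x|^2)/m_i=2\tr\Theta(p_i)/m_i$. The Cauchy argument above shows that $(X_n,\rho_n)$ has a Gaussian limit, whose covariance is the limit of these numbers.

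On the other hand, $\det T_n$ is homogeneous of degree $n$ in $b$, the norm $|b|$ is independent of $b/|b|$, and
\[n\log|b|=\frac n2\log N+\frac{\sqrt n}{2\beta}\rho_n+o_{\PP}(\sqrt n).\]
So $X_n-\rho_n/(2\beta)$ differs by $o_{\PP}(1)$ from a variable independent of $\rho_n$, and the limiting covariance equals $1$. Thus $\tr\Theta(p_i)/m_i\to1/2$, and Lemma \ref{polyclt} gives $w\ge1/(4\beta)$. Finally $\E\xi^4>1$, because $\xi$ has a density.

\subsection{Identification of $\chi$}

We stay in the reference case. For $\beta=1$, the different variance of $a_0$ changes $T_n/\sqrt n$ only by a multiple of the identity which tends to zero. So by \cite{BDJ}, the empirical distribution of the singular values of $T_n/\sqrt{2n}$ converges weakly in probability to the image $\mu$ of $\mu_\beta$ under $x\mapsto|x|/\sqrt2$. Its second moment is bounded in expectation.

For $0<\delta<1$, let $\varphi_\delta(s)=\max\{0,\log(\delta/s)\}$. Then $\varphi_\delta\in\mathcal L$ and $\log\max\{s,\delta\}=\log s+\varphi_\delta(s)$. Since $X_n$ is tight,
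\[\frac1n\varphi_\delta[T_n/\sqrt{2n}]\longrightarrow\int\log\max\{s,\delta\}\,d\mu(s)-\chi\qquad\text{in probability.}\]
By \eqref{minmax} and \eqref{top}, the left hand side lies between $0$ and $n^{-1}f^{\varphi_\delta}_{n-1}(y)+o_{\PP}(1)$. The nonnegative variable $n^{-1}f^{\varphi_\delta}_{n-1}(y)$ has mean tending to $\chi(\varphi_\delta)$. Consequently
\[0\le\int\log\max\{s,\delta\}\,d\mu(s)-\chi\le\chi(\varphi_\delta)\le\frac{g_m^{\varphi_\delta}}m+\frac{C\log^4(2m)}m\]
for every $m$, where we used \eqref{mean}. For fixed $m$, $g_m^{\varphi_\delta}\to0$ as $\delta\to0$ by dominated convergence. Letting $\delta\to0$ and then $m\to\infty$, we find that the logarithm is integrable and that
\[\chi=\int\log s\,d\mu(s)=\int\log|x|\,d\mu_\beta(x)-\tfrac12\log2 .\]
Hence $X_n$ is the variable in the statement of the theorem.
\hfill$\Box$

\section{Proofs of the lemmas}
\label{sec:tech}

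\subsection{Proof of Lemma \ref{glue}}

Let $\nu$ be the size of $Q$. We first show that for every integer $r\ge1$,
\begin{equation}\label{lowrank}
\|Q-Q'-L\|\le C\nu2^{-r}\quad\text{for some $L$ of rank at most }Cr\log(2\nu).
\end{equation}
This is the usual multipole argument, see \cite{MRT,CGSXZ}.

Let $B=\{j_0,\dots,j_1\}$ be the index set of a diagonal block of $Q'$, and let $\mathbb D_B$ be the disc with diameter $[j_0-\frac12,j_1+\frac12]$. For $j\in B$ we have
\[(Q-Q')_{jl}=\sin(\pi(j-l)/2)\,h_l(j),\]
where $h_l$ is holomorphic on $\mathbb D_B$ and bounded there by an absolute constant. Indeed, for the first pair, $h_l=0$ if $l\in B$ and $h_l(z)=1/(\pi(z-l))$ otherwise. For the second pair, put $u=\pi(z-l)/2n$. If $l\notin B$, then $h_l(z)=1/(2n\sin u)$, and $\frac12\le|\operatorname{Re}z-l|\le2n-\frac12$ implies $|\sin u|\ge1/(2n)$. If $l\in B$, then $h_l(z)=(1/\sin u-1/u)/(2n)$ and $|u|\le\pi/2$.

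For a real point $c\in\mathbb D_B$, let $\delta(c)$ be its distance to the boundary. The set $B$ is covered by $O(\log(2\nu))$ intervals $\{|x-c|\le\delta(c)/2\}$: take for $c$ the center of the disc and the points with $\delta(c)=1,2,4,\dots$ Assign each $j\in B$ to one such interval, and replace $h_l(j)$ by the first $r$ terms of its Taylor series at $c$. By Cauchy's estimates, the error in each entry is at most $C2^{-r}$. For each interval, each Taylor term gives a matrix of rank at most two. This proves \eqref{lowrank}.

Now choose $r\le C\log K$ so that the error in \eqref{lowrank} is at most $K^{-4}$. Write $M=M(D,Q)$, $M'=M(D,Q')$ and $M''=M'+(D+\ii I)L$. Then $\|M-M''\|\le K^{-3}$. So the singular values of $M''$ lie in $[1/(2K),2K]$, and
\[|\varphi[M]-\varphi[M'']|\le\nu\cdot2K\cdot K^{-3}\le1 .\]
The counting functions of the singular values of $M'$ and $M''$ differ by at most the rank of $L$, which is $O(\log^2K)$. The total variation of $\varphi$ on $[1/(2K),2K]$ is at most $2\log(2K)$. Integration by parts gives $|\varphi[M'']-\varphi[M']|\le C\log^3K$.
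\hfill$\Box$

\subsection{Proof of Lemma \ref{inverse}}

Write $M=M(D,Q)=(D+\ii I)Q-\ii I$ and $R=QM^{-1}$. Since $M^{\mathsf T}Q=QM$, the matrix $R$ is complex symmetric. Differentiating in the diagonal entries of $D$, we get $\partial\log\det M/\partial d_j=R_{jj}$, and then
\begin{equation}\label{hessian}
\frac{\partial^2\log\det M}{\partial d_j\,\partial d_l}=-R_{jl}R_{lj}=-R_{jl}^2 .
\end{equation}
Moreover,
\begin{equation}\label{MR}
M^{-1}=\ii\big(I-(D+\ii I)R\big).
\end{equation}
The polynomial $\det M$ is not identically zero, since it does not vanish at $D=-\ii I$.

Next, let $x\in\R^q$ have independent coordinates with densities bounded by $c$, and let $\Pi$ be a nonzero complex polynomial of degree at most $\nu$. Fix all coordinates but $x_k$. If $|\partial_k\Pi/\Pi|>s$, then $x_k$ is within $\nu/s$ of one of at most $\nu$ roots. This has probability at most $2c\nu^2/s$. The same applies to each $\partial_l\Pi$ which is not identically zero. From
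\[\partial_k\partial_l\log\Pi=\frac{\partial_k\partial_l\Pi}{\partial_l\Pi}\,\frac{\partial_l\Pi}\Pi-\frac{\partial_k\Pi}\Pi\,\frac{\partial_l\Pi}\Pi\]
we obtain
\begin{equation}\label{cartan}
\PP\Big(\max_{k,l}|\partial_k\partial_l\log\Pi(x)|>2s^2\Big)\le\frac{4cq^2\nu^2}s .
\end{equation}

For (i), we apply \eqref{cartan} to $\Pi(x)=\det M(\pm D_x,S_m)$ under $\gamma$. With \eqref{hessian}, \eqref{MR} and Markov's inequality for $\|D_x\|$, this gives $\gamma(K>Cms^2)\le Cm^4/s$ for $s\ge1$. The moment bound follows.

For (ii), we apply \eqref{cartan} with $x=b$ and $s=n^7$ to the $O(n^2)$ determinants in question, viewed as polynomials in $b$. With probability tending to one, the Hessians of all their logarithms are bounded by a fixed power of $n$, and so is $\|D\|$. By \eqref{MR}, it remains to bound $R$ in each case.

For an interval $B$, the determinant is a function of $y_B=U_Bb$, and $U_BU_B^{\mathsf T}=I$. So the norm of the Hessian in $y_B$ is at most that of the Hessian in $b$, and \eqref{hessian} applies. For $Q=P$ and $\beta=2$, the vector $(d_j)$ is the image of $b$ under a unitary matrix, and \eqref{hessian} applies again. For $Q=P$ and $\beta=1$, the triangular form of $M$ gives $\|R\|=\sqrt{2n}\,\|T_n^{-1}\|$. As $T_n$ is real symmetric,
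\[\|T_n^{-1}\|^2\le\tr T_n^{-2}=-\partial_{a_0}^2\log\det T_n ,\]
which completes the proof.
\hfill$\Box$

\subsection{Interpolation and smoothing}

We prepare two tools for the remaining proofs. Let $b'$ be a standard Gaussian vector independent of $b$, and set $b^t=\sqrt t\,b+\sqrt{1-t}\,b'$ for $0\le t\le1$. Put $c_{k,2}=\E b_k^2-1$ and $c_{k,s}=\kappa_s(b_k)$ for $s\ge3$. Let $G$ be a smooth function on $\R^N$ whose derivatives grow at most polynomially. Then for every $\ell\ge2$,
\begin{equation}\label{interpolation}
\frac d{dt}\E G(b^t)=\sum_k\sum_{s=2}^{\ell}\frac{c_{k,s}\,t^{s/2-1}}{2(s-1)!}\,\E\partial_k^sG(b^t)+O\Big(\sum_kA_k\Big),
\end{equation}
provided that $|\E[\partial_k^{\ell+1}G(b^t)\mid b_k=x]|\le A_k(1+|x|)^{e}$ for all $x$ and some fixed $e$.

This is the cumulant expansion of \cite{KKP,LP}. To check it, let $h(x)=\E[\partial_kG(b^t)\mid b_k=x]$. After Gaussian integration by parts, the index $k$ contributes
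\[\frac1{2\sqrt t}\E[b_kh(b_k)]-\frac12\E\partial_k^2G(b^t)\]
to the derivative. The identity $\E[b_kh(b_k)]=\sum_{s=2}^\ell\kappa_s(b_k)\E h^{(s-1)}(b_k)/(s-1)!$ is exact for polynomials of degree less than $\ell$. In general Taylor's formula bounds the error by $Ct^{\ell/2}A_k$.

The second tool is an integration by parts formula. It is obtained by splitting off a smooth component of each entry, as in \cite{BC}.

\begin{lem}\label{smooth}
Let $q\le4n^{11/20}$, and let $u_1,\dots,u_N\in\R^q$ satisfy $\sum_ku_ku_k^{\mathsf T}=I$ and $|u_k|^2\le2q/n$. Let $x=\sum_k\eta_ku_k$ with independent real variables $\eta_k$. Suppose that each $\eta_k$, with at most one exception, has a density bounded below by $c_0$ on an interval of length $c_0$. Then, for large $n$ and with $C$ depending only on $c_0$:
\begin{itemize}
\item[(i)] for $1\le r\le5$, every tensor $\Delta$ of order $r$ and every smooth function $G$ which is bounded together with its derivatives,
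\[|\E\langle\nabla^rG(x),\Delta\rangle|\le C|\Delta|\big(\|G(x)\|_{L^2}+e^{-n^{1/3}}\sup|\nabla^rG|\big);\]
\item[(ii)] for $z\in\R^q$, the total variation distance between $x$ and $x+z$ is at most $C(|z|+e^{-n^{1/3}})$.
\end{itemize}
\end{lem}

\noindent\textbf{Proof:}
Fix a $C^1$ probability density $\psi$, supported in an interval of length $c_0$, with $J=\int\psi'^2/\psi<\infty$. For some $c>0$, the density of each regular $\eta_k$ dominates $5c\,\psi(\cdot-z_k)$ for a suitable $z_k$. We can therefore generate $\eta_k$ by first drawing an independent label in $\{0,\dots,5\}$. Each nonzero label has probability $c$, and given such a label, $\eta_k$ has density $\psi(\cdot-z_k)$. The possible exception receives the label $0$.

For $1\le i\le5$, let $\Gamma_i$ be the sum of $u_ku_k^{\mathsf T}$ over the indices with label $i$. Then $\E\Gamma_i\ge cI/2$. The matrix Chernoff inequality \cite[Theorem 1.1]{Tr} states the following: if $\Gamma$ is a sum of independent nonnegative $q\times q$ matrices of norm at most $\varrho$ and $\E\Gamma\ge\lambda I$, then $\Gamma\ge\lambda I/2$ with probability at least $1-qe^{-\lambda/(8\varrho)}$. Here $\varrho\le8n^{-9/20}$. So the event $\mathcal G$ that $\Gamma_i\ge cI/4$ for all $i$ has probability at least $1-e^{-n^{1/3}}$.

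Condition on labels for which $\mathcal G$ holds, and define
\[\sigma_i=-\Gamma_i^{-1}\sum_{k\text{ with label }i}\frac{\psi'}\psi(\eta_k-z_k)\,u_k .\]
These vectors are independent and centered, with covariances $J\Gamma_i^{-1}\le CI$. Integrating by parts in the variables with label $1$, then in those with label $2$, and so on, we get
\[\E\langle\nabla^rG(x),\Delta\rangle=\E\big[G(x)\langle\sigma_1\otimes\dots\otimes\sigma_r,\Delta\rangle\big]\]
for the conditional expectations. By independence, the last scalar product has second moment at most $C|\Delta|^2$. The Cauchy--Schwarz inequality on $\mathcal G$ and the trivial bound on its complement give (i). For (ii), apply the same identity with $r=1$ and $\Delta=z$ to $G(\cdot+\tau z)$, and integrate over $0\le\tau\le1$.
\hfill$\Box$

\medskip
The variables $b_k^t$ satisfy the density condition of Lemma \ref{smooth} uniformly in $t$. Indeed, for some fixed $c>0$, one of the two summands $\sqrt t\,b_k$ and $\sqrt{1-t}\,b'_k$ has a density bounded below on an interval of length $2c$. The other one has bounded variance, so it gives a mass bounded below to some interval of length $c$.

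\subsection{Proof of Lemma \ref{compare}}

Let $u_k$ be the columns of $U_B$ and $x_t=U_Bb^t$, so that $x_1=y_B$ and $x_0$ has law $\gamma$. Put $\epsilon=m^{7/4}/n\le n^{-3/80}$.

The tensor $\Delta_s=\sum_kc_{k,s}u_k^{\otimes s}$ is the difference between the cumulant tensors of order $s$ of $y_B$ and of $\gamma$. The set $B$ contains no resonant triple and $O(m^3)$ resonant quadruples. So \eqref{cum} gives
\[|\Delta_2|\le C\frac mn,\qquad|\Delta_3|\le C\Big(\frac mn\Big)^{3/2},\qquad|\Delta_4|\le C\frac{m^{3/2}}n,\]
and all three norms are $O(\epsilon)$. Furthermore,
\[\sum_k|u_k|^5\le Cm^{5/2}n^{-3/2}\le C\epsilon\,n^{-7/80}.\]

For a bounded measurable $G$, let $\tilde G$ be its convolution with $\mathcal N(0,n^{-6}I)$. Its derivatives up to order five are bounded by $n^C\|G\|_\infty$. We apply \eqref{interpolation} with $\ell=4$ to $\tilde G(U_B\,\cdot)$. The main terms are bounded multiples of $\E\langle\nabla^s\tilde G(x_t),\Delta_s\rangle$, and we estimate them by Lemma \ref{smooth}(i). The same lemma, applied conditionally on $b_k$ with the tensor $u_k^{\otimes5}$, allows us to take $A_k=C|u_k|^5\|G\|_\infty$. Hence
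\begin{equation}\label{derivative}
\Big|\frac d{dt}\E\tilde G(x_t)\Big|\le C\epsilon\big(\|\tilde G(x_t)\|_{L^2}+n^{-7/80}\|G\|_\infty\big).
\end{equation}
By Lemma \ref{smooth}(ii), we also have
\begin{equation}\label{unsmooth}
|\E\tilde G(x_t)-\E G(x_t)|\le Cn^{-2}\|G\|_\infty .
\end{equation}
We first use \eqref{derivative} and \eqref{unsmooth} for the function $G^2$, bounding the $L^2$ norm by the supremum. With Jensen's inequality, this gives
\[\|\tilde G(x_t)\|_{L^2}^2\le\E\widetilde{G^2}(x_t)\le\gamma(G^2)+C\epsilon\|G\|_\infty^2 .\]
We insert this in \eqref{derivative}, integrate over $t$ and use \eqref{unsmooth} at both ends. The result follows, since $\sqrt\epsilon\le n^{-3/160}\le n^{-1/60}$.
\hfill$\Box$

\subsection{Proof of Lemma \ref{variance}}

If $B\in\mathcal D(m)$ contains a resonant triple, then for $j\in B$, either $j$ or $3j$ is within $3m$ of $2n\mathbb Z$. There are $O(1)$ such intervals. They contribute at most $Cn^{1/120}A$ to the sum, which is within the required bound, and we remove them.

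For each remaining $B$, Lemma \ref{compare} applied to $G_B^2$ gives
\[\E G_B(y_B)^2\le A^2+Cn^{-3/80}n^{1/120}A^2\le CA^2 .\]
Suppose that the union of two remaining intervals contains a resonant triple. Then one of them contains a frequency congruent to $\pm j_1\pm j_2$, with $j_1,j_2$ in the other. When $j_1,j_2$ range over a given interval, these frequencies meet $O(1)$ intervals of $\mathcal D(m)$. So there are $O(n/m)$ such pairs. Together with the diagonal terms, they contribute $O(A^2n/m)$ to the second moment.

For every other pair $B\ne B'$, we apply Lemma \ref{compare} to the function $G_B(y_B)G_{B'}(y_{B'})$. It has Gaussian mean zero, norm at most $A^2$ in $L^2(\gamma)$, and supremum at most $n^{1/60}A^2$. Its expectation is therefore $O(A^2m^{7/4}/n)$. Summing over $O(n^2/m^2)$ pairs gives $O(A^2nm^{-1/4})$.
\hfill$\Box$

\subsection{Proof of Lemma \ref{polyclt}}

In this proof, constants depend on $m$ and $p$, and $B$ runs over the $\nu=\lfloor(n-1)/m\rfloor$ complete intervals. We view $Z=Z_n(p)$ as a function on $\R^N$ and evaluate it at $b^t$. Estimates for random variables hold in every $L^r$, uniformly in $t$ and $k$.

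\medskip\noindent\emph{Derivatives of $Z$.}
Let $u_{k,B}$ be the column of $U_B$ with index $k$, so that $|u_{k,B}|=O(n^{-1/2})$. Then
\[\partial_k^sZ=n^{(1-s)/2}\zeta_{k,s},\qquad\zeta_{k,s}=\frac1n\sum_B\big\langle\nabla^sp(y_B),(\sqrt n\,u_{k,B})^{\otimes s}\big\rangle .\]
The summands are polynomials in $y_B$ with bounded degrees and coefficients. Since $p$ is even, $\gamma(\zeta_{k,s})=0$ for odd $s$. Also $\gamma(\zeta_{k,2})=2\alpha_k$, where
\[\alpha_k=\sum_B\langle u_{k,B},\Theta u_{k,B}\rangle=O(1),\qquad\Theta=\Theta(p).\]

Let $\Delta_s^t$ be the difference between the cumulant tensors of order $s$ of $Ub^t$ and of $\gamma$. Its entries are $O(1/n)$ for $s=2$ and $O(n^{1-s/2})$ for $s\ge3$, hence always $O(n^{-s/6})$. Comparing generating series shows that for every polynomial $\Pi$,
\[\E\Pi(Ub^t)=\gamma\Big(\exp\Big(\sum_{s\ge2}\frac{\langle\Delta^t_s,\nabla^s\rangle}{s!}\Big)\Pi\Big).\]
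Let $\Pi$ be a product of boundedly many polynomials with bounded degrees and coefficients, each depending on one $y_B$ and having Gaussian mean zero. Suppose that exactly $e$ intervals occur only once. A term of the expansion vanishes unless each of these $e$ factors is differentiated. Hence
\begin{equation}\label{decorrelation}
\E\Pi(Ub^t)=O(n^{-e/6}).
\end{equation}
There are $O(n^{r+e/2})$ sequences of $2r$ intervals in which exactly $e$ intervals occur once. So the moment of order $2r$ of $\zeta_{k,s}-\gamma(\zeta_{k,s})$ is $O(n^{-r/3})$. Taking $r$ large, we obtain
\begin{equation}\label{zeta}
\zeta_{k,s}-\gamma(\zeta_{k,s})=O(n^{-1/6}),\qquad\max_k|\zeta_{k,s}-\gamma(\zeta_{k,s})|=O(n^{-1/7}).
\end{equation}
In particular $\partial_k^sZ=O(n^{-s/6})$ for all $s\ge1$. Replacing $b_k$ by a number $x$ moves each scalar coordinate of $Ub^t$ by at most $\sqrt{2/n}\,|x-b_k|$. So this last bound also holds conditionally on $b_k=x$, with an additional factor $(1+|x|)^{\deg p}$. Finally, since $U$ has orthonormal rows,
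\begin{equation}\label{gradient}
|\nabla Z|^2=\frac1n\sum_B|\nabla p(y_B)|^2=O(1).
\end{equation}

\medskip\noindent\emph{The characteristic function.}
Fix $\lambda\in\R$ and let $\phi(t)=\E e^{\ii\lambda Z(b^t)}$. We apply \eqref{interpolation} with $\ell=6$. We may take $A_k=Cn^{-7/6}$, so the remainder tends to zero. Each single index $k$ contributes $o(1)$, so the exceptional indices may be treated like the others, and the terms with $s=2$ disappear. The terms with $3\le s\le6$ involve the sums
\[\sum_k\partial_k^{s_1}Z\cdots\partial_k^{s_j}Z,\qquad s_1+\dots+s_j=s .\]
By \eqref{zeta} and \eqref{gradient}, such a sum tends to zero unless $(s_1,\dots,s_j)$ is $(1,2)$ or $(2,2)$, up to order:
\begin{itemize}
\item If at least two of the $s_i$ equal $1$, the sum is at most $|\nabla Z|^2$ times the maximum over $k$ of the remaining factors, which tends to zero.
\item If exactly one equals $1$, we use $\sum_k|\partial_kZ|\le\sqrt N\,|\nabla Z|$. The product of the remaining factors has maximum $O(1/n)$, except in the case $(1,2)$.
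\item If none equals $1$, each summand is $O(n^{-7/6})$, except in the case $(2,2)$.
\end{itemize}

In the case $(1,2)$, let $z=n^{-1/2}U\alpha$, so that $|z|=O(1)$. Then
\[\sum_k\partial_kZ\,\partial_k^2Z=\frac2{\sqrt n}\sum_k\alpha_k\partial_kZ+o(1)=\frac2{\sqrt n}\sum_B\langle\nabla p(y_B),z_B\rangle+o(1).\]
As $\gamma(\nabla p)=0$, \eqref{decorrelation} bounds the second moment of the main term by
\[\frac Cn\Big(\sum_B|z_B|^2+n^{-1/3}\Big(\sum_B|z_B|\Big)^2\Big)=O(n^{-1/3}).\]
So this case is negligible too.

In the case $(2,2)$, we have $\sum_k(\partial_k^2Z)^2=4w_n+o(1)$ with $w_n=n^{-1}\sum_k\alpha_k^2$. The product $(\partial_k^2Z)^2$ appears in $\partial_k^4e^{\ii\lambda Z}$ with the factor $-3\lambda^2e^{\ii\lambda Z}$. Thus, uniformly in $t$,
\[\phi'(t)=-\kappa_4(\xi)\lambda^2w_n\,t\,\phi(t)+o(1),\]
and $\phi(1)=\phi(0)e^{-\kappa_4(\xi)w_n\lambda^2/2}+o(1)$. At $t=0$ the summands of $Z$ are i.i.d., so that $\phi(0)\to e^{-v(p)\lambda^2/2}$.

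\medskip\noindent\emph{The limit of $w_n$.}
Let $k$ be non-exceptional, $\theta=\pi k/n$ and $B=\{lm+1,\dots,lm+m\}$. The explicit form of $U$ gives
\[n\langle u_{k,B},\Theta u_{k,B}\rangle=h_0(\theta)+\operatorname{Re}\big(h_1(\theta)e^{2\ii lm\theta}\big),\]
with trigonometric polynomials $h_0,h_1$ depending only on $\beta$ and $\Theta$. Summing over $l$, we get $\alpha_k=h_0(\theta)/m+O(1/(n|\sin m\theta|))$. Since the $\alpha_k$ are bounded, $w_n$ differs by $o(1)$ from a Riemann sum for $h_0^2/m^2$. It therefore has a limit $w(p)$, which does not depend on the law of $\xi$.

The $\alpha_k$ are the diagonal entries of $\sum_BU_B^{\mathsf T}\Theta U_B$. This matrix has trace $\nu\tr\Theta$ and squared Euclidean norm $\nu|\Theta|^2$. Hence
\[\frac{(\nu\tr\Theta)^2}N\le\sum_k\alpha_k^2\le\nu|\Theta|^2 .\]
The second Hermite component of $p$ is $\langle x,\Theta x\rangle-\tr\Theta$, so that $2|\Theta|^2\le\gamma(p^2)$. Dividing by $n$ and using $\nu/n\to1/m$ and $N/n\to\beta$ gives the two bounds on $w(p)$.
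\hfill$\Box$

\end{document}
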